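\documentclass[a4paper,10pt]{article}
\usepackage{fullpage,parskip,amsmath,amssymb,amsthm,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{maintheorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\V}{\mathbb{V}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\Y}{\mathcal{Y}}
\newcommand{\Sp}{\mathcal{S}}
\newcommand{\e}{\varepsilon}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\sfd}{\mathsf{d}}
\newcommand{\di}{\,\mathrm{d}}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\II}{\mathrm{II}}
\newcommand{\Ric}{\mathrm{Ric}}
\newcommand{\vol}{\mathrm{vol}}
\newcommand{\Per}{\mathrm{Per}}
\newcommand{\rcd}{\mathsf{RCD}}
\newcommand{\be}{\mathsf{BE}}
\DeclareMathOperator{\dv}{div}

\title{On almost extremal scalar curvature and synthetic Ricci curvature lower bounds}
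\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider closed manifolds of any dimension $n\ge3$ without metrics of positive scalar curvature, and metrics whose scalar curvature is almost as large as the Yamabe invariant allows. Under a uniform isoperimetric inequality, we prove that they subconverge to an $\rcd(K,n)$ space. The convergence is spectral, and it is measured Gromov--Hausdorff after sets of vanishing volume and perimeter are removed. No bound on the Ricci curvature is assumed. As an application, we obtain a stability theorem for the scalar curvature rigidity of tori in every dimension.
\end{abstract}

\tableofcontents

\section{Introduction}
Let $M$ be a closed connected manifold of dimension $n\ge3$, and write $R_g$ for the scalar curvature of a smooth Riemannian metric $g$. The Yamabe invariant of $M$ is
\[
\Y(M)=\sup_g\inf_{\phi>0}\frac{\int_M(c_n|\nabla\phi|^2+R_g\phi^2)\di\vol_g}{\|\phi\|^2_{L^{2n/(n-2)}(\vol_g)}},\qquad c_n=\frac{4(n-1)}{n-2}.
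\]
It is non-positive exactly when $M$ carries no metric of positive scalar curvature, and we only consider such manifolds. Examples are tori \cite{GL} and K\"ahler surfaces of non-negative Kodaira dimension \cite{LeB}. Set
\[
K(g):=\frac{\Y(M)}{n\,\vol_g(M)^{2/n}},\qquad \e(g):=nK(g)-\min_MR_g .
\]
When $\Y(M)=0$, this reads $K(g)=0$ and $\e(g)=-\min R_g$. The deficit $\e(g)$ is non-negative, and it vanishes only if $\Ric_g=K(g)g$. This classical fact goes back to Bourguignon when $\Y(M)=0$; see \cite{KW,Sch}. On the torus it leads to the rigidity in Geroch's conjecture: a metric with $R_g\ge0$ is flat.

The \emph{stability problem} asks what is left of this conclusion when $\e(g)$ is only small. For tori it was raised by Gromov \cite{Gro}, who asked for a weak sense in which suitably normalised metrics with $R_g\ge-\e$ approach flat ones; see also \cite{Sor}. For a general $M$ it is the problem of describing maximising sequences for the Yamabe invariant, studied in dimension three by Anderson \cite{And}. The classical argument does not help, because it perturbs $g$ by its Ricci tensor, over which there is no control. Moreover the distance can behave badly, since thin tubes may be turned into shortcuts \cite{LNN,KX}.

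The closest results known to us concern tori. In dimension three there are stability theorems under isoperimetric and other hypotheses, based on harmonic maps \cite{ABK,BC}. Those in higher dimensions use a special structure or further curvature information, such as almost Euclidean entropy (Lee, Naber and Neumayer \cite{LNN}) or a lower Ricci bound (Bryden and Xie \cite{BX}). For the three-dimensional positive mass theorem, Dong and Song \cite{DS} proved Gromov--Hausdorff stability after the removal of a set with small boundary area, as conjectured by Huisken and Ilmanen. We adopt their notion of convergence. We know of no earlier theorem of this kind for a general $M$, where there is no model space to compare with.

Let $\mu=\vol_g/\vol_g(M)$, and let $\Per$ be the perimeter divided by $\vol_g(M)$. For fixed $\alpha\in[n,\infty)$ and $\Lambda\ge1$, we assume that
\begin{equation}\label{iso}
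\min\{\mu(A),1-\mu(A)\}^{1-1/\alpha}\le\Lambda\,\Per(A)\qquad\text{for all Borel sets }A\subset M .
\end{equation}
Our main result says that the lower Ricci bound survives in the synthetic sense.

\begin{maintheorem}[see Theorems \ref{thm:RCD} and \ref{thm:GH}]\label{main}
Let $(M_j,g_j)$ be closed connected $n$-manifolds with $\Y(M_j)\le0$ which satisfy \eqref{iso}. Assume that $K(g_j)\to K\in\R$ and $\e(g_j)\to0$. Then there is a compact $\rcd(K,n)$ space $(X,\sfd,\m)$ with $\m(X)=1$ such that, along a subsequence, the following hold.
\begin{itemize}
\item[(i)] For every $k$, the $k$-th eigenvalue of the Laplacian of $g_j$ converges to that of $X$. (For $k\ge1$ the latter is $\infty$ if $X$ is a point.)
\item[(ii)] There are compact sets $\Omega_j\subset M_j$ with $\mu_j(\Omega_j)\to1$ and $\Per(\Omega_j)\to0$ which, endowed with their intrinsic length distances and with $\mu_j$, converge to $(X,\sfd,\m)$ in the measured Gromov--Hausdorff sense.
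\end{itemize}
\end{maintheorem}

Collapse is allowed in Theorem \ref{main}. It is excluded by a normalisation such as $g_j\ge\Lambda^{-2}g_0$ with bounded volume.

\begin{maintheorem}[see Section \ref{sec:tori}]\label{main2}
Assume in addition that $\vol_{g_j}(M_j)\le\Lambda$, and that there are smooth surjective $\Lambda$-Lipschitz maps $F_j$ from $M_j$ to a fixed closed Riemannian $n$-manifold $N$. Then $\m$ is a multiple of $\mathcal H^n$. If moreover $K=0$, $N=\R^n/\Z^n$, and the $M_j$ are oriented with $\deg F_j\ne0$, then $X$ is a flat $n$-torus.
\end{maintheorem}

In particular, metrics $g_j\ge\Lambda^{-2}g_0$ on $T^n$ with bounded volume, \eqref{iso} and $R_{g_j}\ge-1/j$ subconverge to a flat torus in the sense of (i) and (ii). This answers Gromov's question, under these normalisations, in all dimensions.

\begin{remark}[On the isoperimetric assumption]
Some hypothesis excluding thin necks is needed. Take a sphere with positive scalar curvature whose Ricci tensor has a negative eigenvalue somewhere, and attach a small flat torus by a thin Gromov--Lawson neck. This gives metrics on $T^n$ with $\e(g_j)\to0$ whose bulk converges to that sphere.
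\end{remark}

\begin{remark}[On the limit space]
We prove only the lower Ricci bound. Apart from the case of tori, we do not show that $X$ is Einstein on an open dense set. Nor do we show that unit volume alone prevents collapse.
\end{remark}

\textbf{Main ideas and organisation of the paper.}
We follow the route by which Mondino and Ryborz \cite{MR} relate distributional and synthetic Ricci bounds. In their work the Ricci tensor is only paired, through an integrated Bochner formula, with vector fields in $L^\infty\cap W^{1,2}$. They compare such fields with gradients, identify the Cheeger energy, and reach the $\rcd$ condition through the Bakry--\'Emery condition (Section \ref{sec:BE}).

Here no Ricci bound is given, even in the distributional sense. Our main step is to produce the integrated Bochner inequality, for a sufficiently rich family of bounded Sobolev fields, from scalar curvature alone (Proposition \ref{prop:key}). To do so we apply the definition of $\Y(M)$ to the graph of a solution of a mean curvature equation. The scalar curvature of the graph is given by the identity of Schoen and Yau \cite{SY}, in which the Hessian has the favourable sign pointwise.

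In Section \ref{sec:first} we construct the limit space and its first order calculus, in the framework of spectral convergence \cite{KK,KS}. In Section \ref{sec:second} we localise the integrated inequality by testing it on a rapidly rotating spiral, a device borrowed from Nash \cite{Nash}. Section \ref{sec:GH} constructs the sets $\Omega_j$ and proves Theorem \ref{main2}.

\subsection*{Notation}
We write $\|\cdot\|$ for the $L^2$ norm with respect to the relevant probability measure. Vector fields and $1$-forms are identified, and $V(h)$ is the derivative of $h$ along $V$. The letter $C$ denotes constants that may change from line to line.

\section{The Bakry--\'Emery condition}\label{sec:BE}
Let $X$ be a compact metrisable space and $\m$ a Borel probability measure with full support. Let $\E$ be a strongly local Dirichlet form on $L^2(\m)$ with domain $\V\ni1$, carr\'e du champ $\Gamma$, generator $\Delta$ and heat flow $P_s$. The condition $\be(K,n)$ requires
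\begin{equation}\label{BE}
\int\Big(\tfrac12\Delta\psi\,\Gamma(v)-\psi\,\Gamma(v,\Delta v)\Big)\di\m\ge\int\psi\Big(K\Gamma(v)+\tfrac1n(\Delta v)^2\Big)\di\m
\end{equation}
for all $v\in D(\Delta)$ with $\Delta v\in\V$ and all $0\le\psi\in D(\Delta)$ with $\psi,\Delta\psi\in L^\infty$.

\begin{theorem}\label{thm:AGS}
Assume $\be(K,n)$ with $K\le0$.
\begin{itemize}
\item[(a)] For $u\in\V$ and $s>0$, $\ \Gamma(P_su)+\frac{2s}n(\Delta P_su)^2\le e^{-2Ks}P_s\Gamma(u)$.
\item[(b)] Suppose that every $u\in\V$ with $\Gamma(u)\le1$ has a continuous representative, and that
\[
\sfd(x,y):=\sup\{u(x)-u(y):\Gamma(u)\le1\}
\]
is a distance inducing the topology. Then $(X,\sfd,\m)$ is an $\rcd(K,n)$ space and $\E$ is twice its Cheeger energy. In particular $X$ is geodesic, and $\Gamma(u)\le1$ holds exactly for the $1$-Lipschitz functions.
\end{itemize}
\end{theorem}
Part (a) is contained in \cite[Cor.\,2.3]{AGS}. Part (b) is \cite[Thms.\,1.2, 3.14, 3.17]{AGS}, with the dimension bound from \cite{EKS,AMS,CM}.

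\section{A weak Bochner inequality from scalar curvature}
In this section $(M,g)$ is a closed connected manifold with $\Y(M)\le0$, and $K=K(g)$, $\e=\e(g)$.

\subsection{The scalar curvature of a graph}
\begin{lemma}\label{lem:eig}
For every metric $\bar g$ on $M$, the lowest eigenvalue $\lambda$ of $-c_n\Delta_{\bar g}+R_{\bar g}$ satisfies $\lambda\le nK(\bar g)$.
\end{lemma}
\begin{proof}
We have $\lambda\le0$, since otherwise $\bar g$ would be conformal to a metric of positive scalar curvature. By H\"older's inequality, the Yamabe quotient of any $\phi$ is then at least $\lambda\,\vol_{\bar g}(M)^{2/n}$.
\end{proof}

Given $v\in C^\infty(M)$, identify its graph in $M\times\R$ with $(M,\bar g)$, where $\bar g=g+dv\otimes dv$. Bars refer to $\bar g$. Put
\[
W=\sqrt{1+|\nabla v|^2},\quad \xi=\frac{\nabla v}W,\quad H=\dv\xi,\quad \II=\frac{\nabla^2v}W,\quad q=\bar\nabla\log W,\quad \bar\mu=W\mu .
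\]
The norms of $\II$, $q$ and $\bar\nabla h$ are taken with respect to $\bar g$. For every smooth $h$,
\begin{equation}\label{elem}
|\nabla h|\le W|\bar\nabla h|,\qquad \xi(h)=W\,\bar g(\bar\nabla v,\bar\nabla h),\qquad |\bar\nabla v|^2=|\xi|^2=1-W^{-2},\qquad \bar\Delta v=H/W .
\end{equation}
The Jacobi equation for vertical translations is Bochner's formula on the graph:
\begin{equation}\label{jacobi}
\bar\Delta\log W=|\II|^2+|q|^2+\Ric_g(\xi,\xi)+\xi(H).
\end{equation}
Here the Ricci tensor is paired with the bounded field $\xi$. The same term occurs in the Gauss equation $\bar R=R_g-2\Ric_g(\xi,\xi)+H^2-|\II|^2$. Eliminating it gives the Schoen--Yau identity
\begin{equation}\label{SY}
\bar R=R_g+|\II|^2+H^2+2\xi(H)+2|q|^2-2\bar\Delta\log W .
\end{equation}

\begin{lemma}\label{lem:exist}
Let $t\in(0,1)$ and $f\in C^\infty(M)$ with $|f|\le1$. There is $u\in C^\infty(M)$ with $|u|\le1$ such that the graph of $v=tu$ satisfies $WH=t(u-f)$. Equivalently,
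\begin{equation}\label{pde}
\Delta u-t^2W^{-2}\,\nabla^2u(\nabla u,\nabla u)=W\dv(\nabla u/W)=u-f .
\end{equation}
\end{lemma}
\begin{proof}
We use the continuity method with data $sf$, $s\in[0,1]$. By the maximum principle the linearisation is invertible and $|u|\le1$. By the standard theory of quasilinear equations \cite{GT}, it remains to bound the gradient in terms of $g$, $f$ and $t$. We argue as in \cite{Kor}.

Let $b=t(u-sf)$, so that $|b|\le2$. By \eqref{elem},
\[
\xi(H)=\xi(b)/W-b\,\bar g(\bar\nabla v,q)\ge-|\nabla f|-2|q| .
\]
At a maximum point of $\log W+\beta v$, where $\beta>0$, we have $q=-\beta\bar\nabla v$. So \eqref{jacobi} gives $0\ge\beta^2|\xi|^2-4\beta-C(g,f)$ there. For large $\beta$ this forces $|\xi|^2\le\frac12$ at that point, which bounds $W$ everywhere.
\end{proof}

We chose \eqref{pde} because $WH$ is bounded. This lets us treat the term $\xi(H)$ without differentiating $f$.

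\begin{lemma}\label{lem:graph}
For $u$ as in Lemma \ref{lem:exist}, there is a smooth $\phi>0$ with $\int\phi^2\di\bar\mu=1$ such that, with $\psi=\phi\sqrt W$,
\begin{equation}\label{star}
\int\psi^2|\II|^2\di\mu+\frac4{n-2}\int|\bar\nabla\phi|^2\di\bar\mu\le t^2\int\psi^2(u-f)^2\di\mu-2K\int(W-1)\di\mu+\e .
\end{equation}
\end{lemma}
\begin{proof}
Let $\phi$ be the normalised first eigenfunction of $-c_n\bar\Delta+\bar R$, with eigenvalue $\lambda$. Note that $\int\psi^2\di\mu=1$. By Lemma \ref{lem:eig}, the convexity of $x^{-2/n}$ and $K\le0$,
\[
\lambda\le nK\Big(\int W\di\mu\Big)^{-2/n}\le nK-2K\int(W-1)\di\mu .
\]
Insert \eqref{SY} in $\lambda=\int(c_n|\bar\nabla\phi|^2+\bar R\phi^2)\di\bar\mu$. Integrate $\bar\Delta\log W$ by parts with respect to $\bar\mu$, and $\xi(H)$ with respect to $\mu$. Since $W|2\bar\nabla\phi+\phi q|^2=4|\bar\nabla\psi|^2$ and $c_n-4=\frac4{n-2}$, we get
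\[
\lambda=\frac4{n-2}\int|\bar\nabla\phi|^2\di\bar\mu+\int\Big(4|\bar\nabla\psi|^2-4\psi H\xi(\psi)+\psi^2\big(R_g+|\II|^2+|q|^2-H^2\big)\Big)\di\mu .
\]
Let $b=WH=t(u-f)$. By \eqref{elem},
\[
|4\psi H\xi(\psi)|\le4\psi|b||\xi||\bar\nabla\psi|\le4|\bar\nabla\psi|^2+\psi^2b^2|\xi|^2,\qquad H^2+b^2|\xi|^2=b^2 .
\]
Together with $R_g\ge nK-\e$, this proves \eqref{star}.
\end{proof}

\subsection{Approximation of gradients by bounded Sobolev vector fields}
\begin{proposition}\label{prop:key}
For small $t>0$ there is $\eta(t)$, depending only on $t,n,\Lambda$ and tending to $0$ with $t$, with the following property. Suppose that \eqref{iso} holds, $|K|\le\Lambda$ and $\e\le t^3$. Let $w\in W^{2,2}(M)$ satisfy $|w-\Delta w|\le1$. Then there are a smooth $u$ with $|u|\le1$ and a Lipschitz $\chi:M\to[0,1]$ such that $V:=\chi\nabla u$ satisfies $|V|\le t^{-1/4}$ and
\begin{gather}
\|u-w\|+\|1-\chi\|+\|\nabla\chi\|+\|V-\nabla w\|+\|\dv V-\Delta w\|+\|dV\|\le\eta(t),\label{close}\\
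\|\nabla V\|^2\le\|\Delta w\|^2-K\|\nabla w\|^2+\eta(t).\label{bochner}
\end{gather}
\end{proposition}
\begin{proof}
By approximation we may assume that $f:=w-\Delta w$ is smooth. Note that $|w|\le1$. Take $u,v,\phi,\psi$ from the previous lemmas. Below, $C$ and the terms $o(1)$, as $t\to0$, depend only on $n$ and $\Lambda$.

\emph{Step 1: the weight is almost constant.} Multiplying \eqref{pde} by $u/W$ gives
\begin{equation}\label{energy}
\int\frac{|\nabla u|^2}W\di\mu=\int\frac{u(f-u)}W\di\mu\le\frac14,\qquad \int(W-1)\di\mu=t^2\int\frac{|\nabla u|^2}{1+W}\di\mu\le\frac{t^2}4 .
\end{equation}
So the right hand side of \eqref{star} is at most $Ct^2$, and by \eqref{elem}
\[
\int|\nabla\phi^2|\di\mu\le2\int\phi|\bar\nabla\phi|\di\bar\mu\le Ct .
\]
Since $W-1\le\xi(v)$, $|v|\le t$ and $|H|\le2t$,
\[
0\le1-\int\phi^2\di\mu=\int\phi^2(W-1)\di\mu\le-\int v\big(\phi^2H+\xi(\phi^2)\big)\di\mu\le Ct^2 .
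\]
The $L^1$ Poincar\'e inequality, which follows from \eqref{iso}, now yields
\begin{equation}\label{weight}
\int\big(|\phi^2-1|+|\psi^2-1|\big)\di\mu\le Ct .
\end{equation}

\emph{Step 2: the cut-off.} Put $\chi=\chi_1(|\nabla u|)\chi_2(\phi)$. Here $\chi_1(s)$ equals $1$ for $s\le t^{-1/8}$, vanishes for $s\ge t^{-1/4}$, and is affine in $\log s$ in between. The function $\chi_2(s)$ vanishes for $s\le1-2t^{1/4}$, equals $1$ for $s\ge1-t^{1/4}$, and is affine in between. By \eqref{energy} and \eqref{weight}, $\mu(\{\chi<1\})=o(1)$.

On $G=\{\chi>0\}$ we have $W^2\le1+t^{3/2}$ and $\psi\ge1-2t^{1/4}$. Also $|\II|^2\ge t^2W^{-6}|\nabla^2u|^2$. Hence \eqref{star} gives
\begin{equation}\label{hess}
\int_G|\nabla^2u|^2\di\mu\le\frac{1+o(1)}{t^2}\int\psi^2|\II|^2\di\mu\le C,\qquad\int_G|\nabla\phi|^2\di\mu\le Ct^2 .
\end{equation}
Almost everywhere,
\[
\max\{1,|\nabla u|\}\,|\nabla\chi|\le\Big(\frac8{|\log t|}|\nabla^2u|+t^{-1/2}|\nabla\phi|\Big)1_G ,
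\]
and the right hand side is $o(1)$ in $L^2$. Using \eqref{pde}, we obtain, with errors that are $o(1)$ in $L^2$,
\[
\nabla V=\chi\nabla^2u+o(1),\qquad \dv V=\chi u-f+o(1),\qquad\nabla(\chi u)=V+o(1).
\]
Thus $z=\chi u-w$ satisfies $\dv(V-\nabla w)=z+o(1)$ and $\nabla z=V-\nabla w+o(1)$. Testing the first relation with $z$ gives $\|z\|+\|V-\nabla w\|=o(1)$. All the bounds in \eqref{close} follow.

\emph{Step 3: the sharp constant.} By \eqref{weight} and \eqref{close}, $\int\psi^2(u-f)^2\di\mu=\|\Delta w\|^2+o(1)$. By \eqref{energy},
\[
\int\frac{|\nabla u|^2}W\di\mu=\int w(f-w)\di\mu+o(1)=\|\nabla w\|^2+o(1).
\]
The part of the first integral over $G$ is at least $(1-o(1))\|V\|^2=\|\nabla w\|^2+o(1)$, so the part over $M\setminus G$ is $o(1)$. As $W=1+o(1)$ on $G$, we conclude that
\[
\frac2{t^2}\int(W-1)\di\mu=\int\frac{2|\nabla u|^2}{1+W}\di\mu\le\|\nabla w\|^2+o(1).
\]
Dividing \eqref{star} by $t^2$ and using \eqref{hess} proves \eqref{bochner}.
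\end{proof}

By homogeneity, the proposition also applies when $|w-\Delta w|$ is bounded by any fixed constant.

\section{First order calculus}\label{sec:first}
From now on $(M_j,g_j)$ is as in Theorem \ref{main}. We enlarge $\Lambda$ so that $|K(g_j)|\le\Lambda$, and we do not relabel subsequences.

\subsection{The limit space}
Let $0=\lambda_{0,j}<\lambda_{1,j}\le\dots$ be the eigenvalues of $g_j$, with orthonormal eigenfunctions $\varphi_{k,j}$ and $\varphi_{0,j}=1$. It is classical \cite{Cha} that \eqref{iso} implies a Sobolev inequality, and hence $\lambda_{1,j}\ge1/C$ and
\begin{equation}\label{heat}
\sum_ke^{-s\lambda_{k,j}}\varphi_{k,j}^2\le Cs^{-\alpha/2}\qquad(0<s\le1).
\end{equation}
In particular $k+\varphi_{k,j}^2\le C(1+\lambda_{k,j})^{\alpha/2}$. Passing to a subsequence, $\lambda_{k,j}\to\lambda_k\in[0,\infty]$. Let $I=\{k:\lambda_k<\infty\}$. The maps $\Phi_j=(\varphi_{k,j})_{k\in I}$ take values in a fixed product $Q$ of compact intervals, and we may assume $(\Phi_j)_\#\mu_j\rightharpoonup\m$. Let $X=\operatorname{supp}\m$. The coordinates $\varphi_k$ are orthonormal in $L^2(\m)$ and satisfy \eqref{heat} on $X$.

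For $f_j\in L^2(\mu_j)$ and $f\in L^2(\m)$, we write $f_j\to f$ if for every $\delta>0$ there is $G\in C(Q)$ with
\[
\|f-G\|<\delta,\qquad\limsup_j\|f_j-G\circ\Phi_j\|<\delta .
\]
Lipschitz functions of finitely many convergent sequences converge. So do their joint laws, together with their second moments. In particular, $f_j^2$ is uniformly integrable.

Suppose that $f_j$ is bounded in $W^{1,2}$. Its part with eigenvalues above $\lambda$ has norm at most $C\lambda^{-1/2}$, and the number of eigenvalues below $\lambda$ is bounded. Hence a subsequence converges to some $f=\sum_{k\in I}\hat f_k\varphi_k$, and
\begin{equation}\label{lsc}
\E(f):=\sum_{k\in I}\lambda_k\hat f_k^2\le\liminf_j\|\nabla f_j\|^2 .
\end{equation}
Applying this to polynomials in the components of $\Phi_j$, we see that the $\varphi_k$ form a basis of $L^2(\m)$. So $\E$ is a closed, densely defined form. Let $\V$ be its domain and $\Delta$ its generator.

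Let $\Sp$ be the span of the $\varphi_k$. For $v\in\Sp$, we denote by $v_j$ the same combination of the $\varphi_{k,j}$.

A \emph{recovery sequence} for $f\in\V$ is a sequence $f_j\to f$ with $\|\nabla f_j\|^2\to\E(f)$. One is obtained by truncating the expansion of $f$ further and further out. If $f$ is bounded, it can be chosen smooth and uniformly bounded. Applying \eqref{lsc} to contractions of $f_j$ shows that $\E$ is a Dirichlet form. Applying it to $f_j+sh_j$ shows that
\begin{equation}\label{pair}
\int\langle\nabla f_j,\nabla h_j\rangle\di\mu_j\to\E(f,h)\qquad\text{if $h_j\to h$ with $\|\nabla h_j\|$ bounded.}
\end{equation}
Thus linear combinations of recovery sequences are recovery sequences.

\subsection{Test vector fields and the carr\'e du champ}
\begin{lemma}\label{lem:fields}
For every $u\in D(\Delta)$ there are Lipschitz vector fields $V_j$ on $M_j$, called \emph{test fields} for $u$, such that
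\begin{itemize}
\item[(V1)] $\|V_j-\nabla u_j\|\to0$ for every recovery sequence $u_j$ of $u$;
\item[(V2)] $\dv V_j\to\Delta u$ and $\|dV_j\|\to0$;
\item[(V3)] $\limsup_j\|\nabla V_j\|^2\le\|\Delta u\|^2-K\E(u)$.
\end{itemize}
\end{lemma}
\begin{proof}
If $u\in\Sp$, then $u_j-\Delta u_j$ is uniformly bounded. Apply Proposition \ref{prop:key} to $w=u_j$, with any $t_j\to0$ such that $t_j^3\ge\e(g_j)$. The general case follows by a diagonal argument, since $\Sp$ is dense in $D(\Delta)$ for the graph norm.
\end{proof}

\begin{proposition}\label{prop:gamma}
After passing to a subsequence, the following hold.
\begin{itemize}
\item[(a)] For each $u\in\V$ there is $|Du|\in L^2(\m)$ such that $|\nabla u_j|\to|Du|$ for all recovery sequences.
\item[(b)] If $u^1_j,\dots,u^k_j$ are uniformly bounded recovery sequences and $\Theta\in C^\infty(\R^k)$, then $\Theta(u^1_j,\dots,u^k_j)$ is a recovery sequence.
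\item[(c)] $\E$ is strongly local, with carr\'e du champ $\Gamma(u)=|Du|^2$.
\end{itemize}
\end{proposition}
\begin{proof}
(a) For $u\in\Sp$, the functions $|V_j|$ are bounded in $W^{1,2}$. So along a subsequence $|\nabla u_j|$ converges for all $u\in\Sp$ with rational coefficients. The claim extends to $\V$ because
\[
\big\||\nabla u_j|-|\nabla v_j|\big\|^2\le\|\nabla(u_j-v_j)\|^2\to\E(u-v).
\]
In the limit, $\Gamma(u):=|Du|^2$ is a pointwise quadratic form with integral $\E(u)$.

(b) Let $z_j$ be a uniformly bounded recovery sequence for $\Theta(u^1,\dots,u^k)$, and let $h_j=\Theta(u^1_j,\dots,u^k_j)-z_j$. Then $h_j\to0$, and both $h_j$ and $\theta^l_j:=\partial_l\Theta(u^1_j,\dots,u^k_j)$ are bounded in $L^\infty\cap W^{1,2}$. For $v\in\Sp$,
\[
\int\theta^l_j\langle\nabla v_j,\nabla h_j\rangle\di\mu_j=-\int h_j\big(\theta^l_j\Delta v_j+\langle\nabla\theta^l_j,\nabla v_j\rangle\big)\di\mu_j\to0,
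\]
since $|\nabla v_j|^2$ is uniformly integrable by (a). By density, the left hand side also tends to $0$ with $u^l_j$ in place of $v_j$. Summing over $l$ and using \eqref{pair} for $z_j$, we get $\|\nabla h_j\|\to0$.

(c) By (a) and (b), $\Gamma$ satisfies the chain and Leibniz rules on $\V\cap L^\infty$. These identify it with the carr\'e du champ and imply strong locality \cite[Ch.\,I, \S5]{BH}.
\end{proof}

\section{Second order calculus}\label{sec:second}
In this section we pass from the global inequality (V3) to the Bakry--\'Emery condition. Let $\mathcal A=D(\Delta)\cap L^\infty(\m)$.

\begin{lemma}\label{lem:L4}
If $u\in\mathcal A$, then $|Du|\in L^4(\m)$. Consequently $\mathcal A$ is closed under composition with smooth functions of several variables, and the usual chain rule for $\Delta$ holds.
\end{lemma}
\begin{proof}
Take a uniformly bounded recovery sequence $u_j$ and test fields $V_j$. Let $h_j=\min\{|V_j|,L\}$. Then
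\[
\int h_j^2\langle V_j,\nabla u_j\rangle\di\mu_j=-\int u_j\dv(h_j^2V_j)\di\mu_j\le C\|\nabla V_j\|\,\|h_j^2\|,
\]
with $C$ independent of $j$ and $L$. In the limit, $h=\min\{|Du|,L\}$ satisfies $\|h^2\|^2\le C\|h^2\|$. Now let $L\to\infty$.
\end{proof}

\begin{proposition}\label{prop:BE}
The form $\E$ satisfies $\be(K,n)$.
\end{proposition}
\begin{proof}
Fix $v\in\Sp$, $a\in\mathcal A$ and $\kappa\ge1$, and put $\gamma=\Gamma(a,v)$. We apply (V3) to the real and imaginary parts of $U=\kappa^{-1}ae^{\ii\kappa v}$, and add the results. By Lemma \ref{lem:L4},
\[
\Delta U=e^{\ii\kappa v}\big(-\kappa a\Gamma(v)+\kappa^{-1}\Delta a+\ii(a\Delta v+2\gamma)\big).
\]
Hence the complex test fields $Z_j$ for $U$ satisfy
\begin{equation}\label{upper}
\limsup_j\|\nabla Z_j\|^2\le\int\Big(\kappa^2a^2\Gamma(v)^2-2a\Delta a\,\Gamma(v)+(a\Delta v+2\gamma)^2-Ka^2\Gamma(v)\Big)\di\m+O(\kappa^{-2}).
\end{equation}

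We next bound the left hand side from below. Let $a_j$ be a smooth, uniformly bounded recovery sequence for $a$, and let $A_j,V_j$ be test fields for $a,v$. We work on $M_j$ and drop the index $j$. By Proposition \ref{prop:gamma}(b),
\[
\|Z-Y\|\to0,\qquad Y:=e^{\ii\kappa v}(\ii aV+\kappa^{-1}A).
\]
For $L\ge1$ put $S=|A|+|V|$, $\zeta=\min\{1,(2-S/L)_+\}$ and
\[
T=-\kappa a\,V\otimes V+\ii\Big(V\otimes A+A\otimes V+\tfrac1n\,a\,\Delta v\,g\Big).
\]
With the Hermitian product on tensors,
\[
\|\nabla Z\|^2\ge\int\Big(2\operatorname{Re}\langle\nabla Z,\zeta e^{\ii\kappa v}T\rangle-\zeta^2|T|^2\Big)\di\mu .
\]
For fixed $\kappa$ and $L$, the tensors $\zeta e^{\ii\kappa v}T$ are bounded in $L^\infty\cap W^{1,2}$. So an integration by parts allows us to replace $Z$ by $Y$ on the right, at a cost $o(1)$ as $j\to\infty$.

On $\{\zeta>0\}$, up to errors that tend to $0$ in $L^2$, (V1) gives
\[
e^{-\ii\kappa v}\nabla Y=T+\kappa^{-1}\nabla A+\ii a\big(\nabla V-\tfrac1n\Delta v\,g\big).
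\]
By (V2), $\nabla V$ is symmetric and has trace $\Delta v$, up to errors of the same kind. Therefore, again up to such errors,
\begin{align*}
\operatorname{Re}\langle e^{-\ii\kappa v}\nabla Y-T,T\rangle&=-a\langle\nabla_VA,V\rangle+2a\langle\nabla_AV,V\rangle-\tfrac2na\langle A,V\rangle\Delta v\\
&=-a\,V(\langle A,V\rangle)+\tfrac32a\,A(|V|^2)-\tfrac2na\langle A,V\rangle\Delta v .
\end{align*}
It follows that
\[
\|\nabla Z\|^2\ge\int\Big((2\zeta-\zeta^2)|T|^2+\zeta a\big(-2V(\langle A,V\rangle)+3A(|V|^2)-\tfrac4n\langle A,V\rangle\Delta v\big)\Big)\di\mu+o(1).
\]
Integrate the two derivatives by parts. The terms containing $\nabla\zeta$ are bounded by
\[
C\big(\|\nabla A\|+\|\nabla V\|\big)\,\big\|S^21_{\{L\le S\le2L\}}\big\| .
\]
By Lemma \ref{lem:L4}, this tends to $0$ as $j\to\infty$ and then $L\to\infty$. The other terms converge by Proposition \ref{prop:gamma}(a) and (V2). In this double limit, $|T|^2$ becomes
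\[
\kappa^2a^2\Gamma(v)^2+2\Gamma(a)\Gamma(v)+2\gamma^2+\tfrac4na\gamma\Delta v+\tfrac1na^2(\Delta v)^2,
\]
and the two derivative terms become $2\gamma(a\Delta v+\gamma)-3\Gamma(v)(a\Delta a+\Gamma(a))$. Hence
\[
\limsup_j\|\nabla Z_j\|^2\ge\int\Big(\kappa^2a^2\Gamma(v)^2+\tfrac1na^2(\Delta v)^2-\big(\Gamma(a)+3a\Delta a\big)\Gamma(v)+4\gamma^2+2a\gamma\Delta v\Big)\di\m .
\]
Compare this with \eqref{upper}. The terms of order $\kappa^2$ cancel, and $\kappa\to\infty$ leaves
\[
\int\Big(\big(a\Delta a+\Gamma(a)\big)\Gamma(v)+a^2(\Delta v)^2+2a\gamma\Delta v\Big)\di\m\ge\int a^2\Big(K\Gamma(v)+\tfrac1n(\Delta v)^2\Big)\di\m .
\]
This is \eqref{BE} for $\psi=a^2$. For a general $\psi$, take $a=\sqrt{\psi+\delta}\in\mathcal A$ and let $\delta\to0$. For a general $v$, use the partial sums of its expansion.
\end{proof}

\begin{theorem}\label{thm:RCD}
With the distance $\sfd$ of Theorem \ref{thm:AGS}, $(X,\sfd,\m)$ is a compact $\rcd(K,n)$ space, and the eigenvalues of its Laplacian are the $\lambda_k$, $k\in I$.
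\end{theorem}
\begin{proof}
By \eqref{heat}, $P_s$ maps $L^1$ to $L^\infty$ with norm at most $Cs^{-\alpha/2}$. Apply Theorem \ref{thm:AGS}(a) to $\varphi_k$ with $s=(1+\lambda_k)^{-1}$. This bounds $\||D\varphi_k|\|_\infty$ by a polynomial in $\lambda_k$. So for $s>0$ the expansion of $P_su$ converges uniformly, together with its gradient, and uniformly over bounded sets of $u\in L^2$.

The functions $u$ with $\Gamma(u)\le1$ and mean zero are bounded in $L^2$. By Theorem \ref{thm:AGS}(a), they satisfy
\begin{equation}\label{sqrt}
\|P_su-u\|_\infty\le\int_0^s\|\Delta P_ru\|_\infty\di r\le C\sqrt s\qquad(s\le1).
\end{equation}
Hence they are continuous, and they form a bounded equicontinuous family. So $\sfd$ is finite and continuous. It separates points, because the coordinates $\varphi_k$ have bounded gradient. As $X$ is compact, $\sfd$ induces its topology, and Theorem \ref{thm:AGS}(b) applies.
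\end{proof}

This proves part (i) of Theorem \ref{main}.

\section{Convergence of the distances}\label{sec:GH}
\subsection{Limits of almost Lipschitz functions}
\begin{lemma}\label{lem:lip}
Let $\rho_j$ be uniformly bounded Borel functions on $M_j$, and let $p_j\to0$. Suppose that
\begin{equation}\label{BV}
\Big|\int\rho_j\dv Y\di\mu_j\Big|\le\int|Y|\di\mu_j+p_j\|Y\|_\infty
\end{equation}
for all Lipschitz vector fields $Y$. Then a subsequence of $\rho_j$ converges to a $1$-Lipschitz function on $X$.
\end{lemma}
\begin{proof}
We use Proposition \ref{prop:key} with $t_j=\max\{\e(g_j)^{1/3},p_j,1/j\}$, so that the resulting fields satisfy $p_j\|V_j\|_\infty\to0$.

Fix $s>0$ and solve $w_j-s\Delta w_j=\rho_j$. Then $w_j-\Delta w_j$ is uniformly bounded. Apply \eqref{BV} to the field $V_j$ associated with $w_j$. By \eqref{close},
\[
\|\nabla w_j\|^2+s\|\Delta w_j\|^2=-\int\rho_j\Delta w_j\di\mu_j\le\|\nabla w_j\|+o(1).
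\]
So $\limsup\|\nabla w_j\|\le1$ and $\limsup\|\rho_j-w_j\|^2\le s$. Since $s$ is arbitrary, a subsequence of $\rho_j$ converges to some $\rho\in\V$.

Now let $\psi,u\in\Sp$, and apply \eqref{BV} to $\psi_jV_j$, where $V_j$ is associated with $u_j$. In the limit,
\[
\Big|\int\psi\,\Gamma(\rho,u)\di\m\Big|=\Big|\int\rho\big(\psi\Delta u+\Gamma(\psi,u)\big)\di\m\Big|\le\int|\psi||Du|\di\m .
\]
As $|Du|$ is bounded and $\Sp$ is dense in $L^2$, we get $|\Gamma(\rho,u)|\le|Du|$ almost everywhere. Letting $u\to\rho$ in $\V$ gives $|D\rho|\le1$.
\end{proof}

\subsection{Construction of the good sets}
\begin{theorem}\label{thm:GH}
Part (ii) of Theorem \ref{main} holds.
\end{theorem}
\begin{proof}
Fix $\delta\in(0,1/100)$. For large $j$ we construct sets $\Omega_j$ with $\mu_j(\Omega_j)\to1$ and $\Per(\Omega_j)\to0$, and Borel $C\sqrt\delta$-isometries $\pi_j:\Omega_j\to X$, where $C$ depends only on $\operatorname{diam}X$. The measures $(\pi_j)_\#\mu_j$ will be asymptotically $5\delta$-close to $\m$ in the $1$-Wasserstein distance. A diagonal argument then proves the theorem.

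\emph{Step 1: removing the shortcuts.} Let $x_1,\dots,x_k$ be a $\delta$-net of $X$. Truncate the expansion of $P_s\sfd(x_l,\cdot)$ for small $s$. By \eqref{sqrt} and Theorem \ref{thm:AGS}(a), this gives $u^l\in\Sp$ with
\[
|u^l-\sfd(x_l,\cdot)|\le\delta,\qquad|Du^l|\le1+\delta .
\]
The map $\Psi=(u^l)_l:X\to(\R^k,|\cdot|_\infty)$ changes distances by at most $4\delta$.

Apply Proposition \ref{prop:key} to $u^l_j$, with $t_j\to0$. We obtain uniformly bounded smooth functions $\hat u^l_j\to u^l$, cut-offs $\chi^l_j$, and fields $V^l_j=\chi^l_j\nabla\hat u^l_j$. The Lipschitz functions
\[
b_j=\operatorname{dist}\big((\chi^l_j\hat u^l_j)_l,\Psi(X)\big)+\sum_l\Big((1-\chi^l_j)+\big(|V^l_j|-1-\delta\big)_+\Big)
\]
are bounded in $W^{1,2}$ and tend to $0$ in $L^2$. Moreover, for $\tau>0$,
\[
\int_\tau^{2\tau}\Per(\{b_j>r\})\di r\le\int_{\{b_j>\tau\}}|\nabla b_j|\di\mu_j\le\frac{\|\nabla b_j\|\,\|b_j\|}\tau .
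\]
Let $\tau=\tau_j\to0$ slowly, smooth $b_j$, and take a regular sublevel set. We get compact smooth domains $D_j$ with $\mu_j(D_j)\to1$, $\Per(D_j)\to0$ and $\sup_{D_j}b_j\to0$.

Let $\sfd_j$ be the intrinsic distance of $D_j$, which is infinite between different components. Put $\Psi_j=(\hat u^l_j)_l$. On $D_j$ we have $|\nabla\hat u^l_j|\le1+\delta+o(1)$ and $\operatorname{dist}(\Psi_j,\Psi(X))=o(1)$. Choose a Borel map $\pi_j:M_j\to X$ such that $\Psi(\pi_jx)$ is a point of $\Psi(X)$ nearest to $\Psi_j(x)$. For large $j$,
\begin{equation}\label{lower}
\sfd(\pi_jx,\pi_jy)\le(1+2\delta)\,\sfd_j(x,y)+5\delta\qquad(x,y\in D_j).
\end{equation}

If $h$ is $1$-Lipschitz on $X$ and $h_j\to h$, then
\begin{equation}\label{inmeas}
\mu_j\big(\{|h_j-h\circ\pi_j|>5\delta\}\big)\to0 .
\end{equation}
Indeed, the law of $(\Psi_j,h_j)$ converges to that of $(\Psi,h)$. So for all $x$ outside a set of measure $o(1)$, the pair $(\Psi_j(x),h_j(x))$ is $o(1)$-close to $(\Psi(x'),h(x'))$ for some $x'\in X$. Then $\sfd(\pi_jx,x')\le4\delta+o(1)$.

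The claim about $(\pi_j)_\#\mu_j$ follows from \eqref{inmeas}. Taking $h=\sfd(x_l,\cdot)$, we also see that $\pi_j$ maps sets of measure $1-o(1)$ to $7\delta$-dense sets, for large $j$.

\emph{Step 2: most intrinsic balls are large.} Let $E_j$ minimise the perimeter among subsets of $D_j$ of measure at least $3/4$. Then $\Per(E_j)\to0$, so $\mu_j(E_j)\to1$ by \eqref{iso}. Let $S_j\subset D_j$ be the support of $1_{E_j}\mu_j$.

Fix $x\in S_j$. Let $B_r$ be the $\sfd_j$-ball about $x$, and let $\vartheta(r)=\mu_j(E_j\cap B_r)>0$. Slicing by $\sfd_j(x,\cdot)$, whose gradient has norm at most $1$ on $D_j$, gives
\[
\Per(E_j\cap B_r)+\Per(E_j\setminus B_r)\le\Per(E_j)+2\vartheta'(r)\qquad\text{for a.e. }r .
\]
As long as $\vartheta(r)\le1/8$, the set $E_j\setminus B_r$ is a competitor. So $\Per(E_j\cap B_r)\le2\vartheta'(r)$, and \eqref{iso} gives $\vartheta^{1-1/\alpha}\le2\Lambda\vartheta'$. Hence
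\begin{equation}\label{balls}
\mu_j(B_\delta)\ge\min\big\{1/8,\,(\delta/2\alpha\Lambda)^\alpha\big\}.
\end{equation}

\emph{Step 3: the upper bound.} We claim that for large $j$,
\begin{equation}\label{upperd}
\sfd_j(y,z)\le\sfd(\pi_jy,\pi_jz)+26\delta\qquad(y,z\in S_j).
\end{equation}
Suppose that this fails along a subsequence, at points $y_j,z_j$. Let $L=\operatorname{diam}X+1$. Put $\rho_j=\min\{\sfd_j(y_j,\cdot),L\}$ on $D_j$ and $\rho_j=L$ elsewhere. Then \eqref{BV} holds with $p_j=L\,\Per(D_j)$, so we may assume that $\rho_j\to\rho$ with $\rho$ $1$-Lipschitz.

By \eqref{balls} and \eqref{inmeas}, the $\delta$-balls about $y_j$ and $z_j$ each contain a point where $|\rho_j-\rho\circ\pi_j|\le5\delta$. With \eqref{lower}, this gives $|\rho_j-\rho\circ\pi_j|\le13\delta$ at $y_j$ and at $z_j$. Since $\rho_j(y_j)=0$, we obtain
\[
\rho_j(z_j)\le\sfd(\pi_jy_j,\pi_jz_j)+26\delta<L .
\]
Thus $\rho_j(z_j)=\sfd_j(y_j,z_j)$, a contradiction.

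\emph{Step 4: conclusion.} Put $\Omega_j=\{x\in D_j:\sfd_j(x,S_j)\le r_j\}$. By the coarea formula, $r_j\in[5\sqrt\delta,6\sqrt\delta]$ can be chosen so that
\[
\Per(\Omega_j)\le\Per(D_j)+\mu_j(D_j\setminus S_j)/\sqrt\delta\to0 .
\]
Every point of $\Omega_j$ is joined to $S_j$, inside $\Omega_j$, by a curve of length at most $6\sqrt\delta$.

Given $y,z\in S_j$, divide a geodesic from $\pi_jy$ to $\pi_jz$ into at most $1+\operatorname{diam}X/\sqrt\delta$ pieces of length at most $\sqrt\delta$. Each interior division point lies within $7\delta$ of the image of a point of $S_j$. By \eqref{upperd}, consecutive points of the resulting chain are joined in $D_j$ by curves that are longer than the corresponding pieces by at most $40\delta$. These curves have length at most $5\sqrt\delta$, so they stay in $\Omega_j$.

Hence the intrinsic distance of $y$ and $z$ in $\Omega_j$ is at most $\sfd(\pi_jy,\pi_jz)+C\sqrt\delta$. It is also at least $\sfd_j(y,z)$. Together with \eqref{lower}, this shows that $\pi_j$ is a $C\sqrt\delta$-isometry on $\Omega_j$.
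\end{proof}

\subsection{Non-collapsing and the case of tori}\label{sec:tori}
\begin{proof}[Proof of Theorem \ref{main2}]
Embed $N$ isometrically in a Euclidean space. By Lemma \ref{lem:lip}, the $F_j$ subconverge to a Lipschitz map $F:X\to N$. The area formula gives $(F_j)_\#\mu_j\ge\Lambda^{-n-1}\vol_N$, and this passes to the limit. So $F$ is onto, and $X$ has Hausdorff dimension at least $n$. On an $\rcd(K,n)$ space of Hausdorff dimension greater than $n-1$, the measure is a multiple of $\mathcal H^n$ \cite{DPG,BGHZ}. This proves the first assertion.

For the second, we claim that $F_*\pi_1(X)\subset\Z^n$ has rank $n$. Otherwise there are $\ell\in\Z^n\setminus\{0\}$ and a Lipschitz function $h:X\to\R$ with $e^{2\pi\ii\,\ell\cdot F}=e^{\ii h}$. Let $h_j$ be a smooth recovery sequence for $h$. The circle-valued maps
\[
z_j=e^{2\pi\ii\,\ell\cdot F_j}e^{-\ii h_j}
\]
have bounded energy and converge to $1$. By the coarea formula, $z_j$ has a regular level set $\Sigma_j$ with
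\[
\operatorname{area}(\Sigma_j)\le\Lambda\int_{\{\operatorname{Re}z_j<0\}}|\nabla z_j|\di\mu_j\to0 .
\]
On the other hand, $\Sigma_j$ is Poincar\'e dual to $F_j^*(\ell\cdot dx)$. Choose $l$ with $\ell_l\neq0$. The form $F_j^*\bigwedge_{p\ne l}dx^p$ has comass at most $\Lambda^{n-1}$, and its integral over $\Sigma_j$ is $\pm\ell_l\deg F_j$. So $\operatorname{area}(\Sigma_j)\ge\Lambda^{1-n}$, a contradiction.

Thus a component $\hat X$ of the pull-back of $\R^n\to\R^n/\Z^n$ is a covering of $X$ with deck group isomorphic to $\Z^n$. It is an $\rcd(0,n)$ space \cite{MW}. By the splitting theorem \cite{Gig} and the argument of Cheeger and Gromoll, $\hat X$ is the product of some $\R^k$ and a compact space. Since $\hat X$ is quasi-isometric to $\Z^n$, we have $k=n$, and the dimension bound forces the compact factor to be a point. An abelian Bieberbach group consists of translations, so $X$ is a flat torus.
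\end{proof}

\end{document}
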